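\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sh}{\operatorname{Sh}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title{Spherical Plancherel formulas for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adjacency operator on the standard Cayley graph of a closed hyperbolic surface group has purely absolutely continuous spectrum, with bounded density. Diagonalizing it splits the regular representation into irreducible, pairwise inequivalent boundary representations. The same holds for small cancellation groups, for certain lattices of hyperbolic buildings and, after enlarging the generating set, for every non-elementary hyperbolic group without non-trivial finite normal subgroups.
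\end{abstract}
\maketitle

{\tiny \textbf{Key words:} Boundary representations, Plancherel formula, absolutely continuous spectrum, surface groups, walls.\\
2020 Mathematics Subject Classification: 22D10 20F67 43A90 47A10}

\section{Introduction}
Harmonic analysis on a discrete group of geometric origin is guided by a few general problems. Two of those put forward by Boucher \cite{Bo} are the following.
\begin{enumerate}
\item Produce irreducible representations from the geometry of the group.
\item Find enough of them to write a Plancherel formula.
\end{enumerate}
For hyperbolic groups, the first is addressed by the boundary representations of Bader--Muchnik \cite{BM} and Garncarek \cite{Ga}, and by the complementary series of \cite{Bo}. This paper is about the second.

The regular representation of such a group has many unrelated decompositions, for instance those induced from cyclic subgroups \cite{Yo}. The counterpart of the spherical Plancherel formula of a symmetric space is the decomposition which diagonalizes the Laplacian of the Cayley graph. For free groups it is well understood. The spectral measure is absolutely continuous \cite{Ke}, and the components are irreducible boundary representations, by Pytlik \cite{Py}, Fig\`a-Talamanca--Picardello \cite{FP} and, with weights on the generators, Fig\`a-Talamanca--Steger \cite{FS}.

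These results, and their relatives for periodic trees \cite{Ao,ABS} and free convolutions \cite{Be}, rest on recursions which come from the tree structure. For surface groups one has estimates of the spectral radius \cite{BCCH}, the absence of eigenvalues \cite{Li}, and the local limit theorem, which concerns the edge of the spectrum \cite{Go}. To our knowledge neither the spectral type nor the irreducibility of the components was known for them.

We now fix the setting. Let $G$ be a group with a finite symmetric generating set $S\not\ni e$. Given non-zero weights with $a_{s^{-1}}=\overline{a_s}$, put
$$(A\xi)(g)=\sum_{s\in S}a_s\,\xi(gs),\qquad \xi\in\ell^2(G).$$
Let $\mu$ be the spectral measure of $A$ at $\delta_e$. Since $A$ commutes with the left regular representation $\lambda$, diagonalizing $A$ gives
$$\lambda=\int^\oplus\pi_x\,d\mu(x),\qquad \delta_e=\int^\oplus v_x\,d\mu(x).$$
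We call $(\pi_x)$ the \emph{spherical series}. We consider four cases.
\begin{itemize}
\item[(A)] The Cayley graph is the $1$-skeleton of a simply connected polygonal $G$-complex, each polygon has an even number $\ge8$ of sides, the links are simple graphs without triangles, and $|S|\ge5$. The weights are arbitrary. This includes the standard presentation of every orientable surface group of genus at least $2$.
\item[(B)] $(G,S)$ is given by a finite $C'(1/12)$ presentation with at least three generators and relators of length $>12$. The weights are arbitrary.
\item[(C)] $G=\langle s_i,\ i\in\mathbb Z/n\mid s_i^k,\,[s_i,s_{i+1}]\rangle$ is the standard lattice of a Bourdon building \cite{Bou}, with $k\ge2$ and $n>4k$. The set $S$ consists of the non-trivial powers of the $s_i$, and $a_s=1$.
\item[(D)] $G$ is any non-elementary hyperbolic group without non-trivial finite normal subgroups, and $S_0$ is any finite symmetric generating set. The set $S\supset S_0$ is the one constructed in Subsection \ref{sub:long}, and $a_s=1$.
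\end{itemize}
In each case $G$ is hyperbolic. Case (D) includes groups with property (T).

\medskip
{\bf Theorem 1.}
\textit{In cases \textup{(A)--(D)}, $d\mu=\rho(x)\,dx$ with $\rho$ bounded. In particular the spectrum of $A$ is purely absolutely continuous.}
\medskip

A variant of the proof gives the same conclusion for many Coxeter groups, and so for the graph of every regular tessellation $\{p,q\}$ with $p$ even and $q\ge5$ (Proposition \ref{prop:cox}).

\medskip
{\bf Theorem 2.}
\textit{In cases \textup{(A)--(D)} there is a Borel set $\Omega$ of full $\mu$-measure such that:}
\begin{enumerate}
\item \textit{the representations $\pi_x$, $x\in\Omega$, are irreducible and pairwise inequivalent;}
\item \textit{each of them is a boundary representation: it acts on a space $L^2(\partial G,\nu_x;\cK_x)$ by}
$$[\pi_x(g)F](\zeta)=\Big[\frac{dg_*\nu_x}{d\nu_x}(\zeta)\Big]^{1/2}c_x(g,\zeta)F(g^{-1}\zeta),$$
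\textit{with $\nu_x$ quasi-invariant and ergodic and $c_x$ a unitary cocycle;}
\item \textit{for every finitely supported function $\phi$ on $G$,}
$$\sum_{g\in G}|\phi(g)|^2=\int_\Omega\|\pi_x(\phi)v_x\|^2\rho(x)\,dx.$$
\end{enumerate}
\textit{Moreover $A$ generates a singular maximal abelian subalgebra of the group von Neumann algebra $\lambda(G)'$.}
\medskip

For the simple random walk on a free group, the last assertion is due to Pytlik and R\u adulescu \cite{Py,Ra}. We do not treat an arbitrary generating set of an arbitrary hyperbolic group, and we do not identify $\nu_x$ or the dimension of $\cK_x$.

Both theorems come from the study of the flux of a wave through a cut of the Cayley graph. If the density were unbounded, normalized Green functions would have almost no flux. If $\pi_x$ were reducible, or equivalent to another member of the series, two independent vectors would have proportional fluxes. We show that negative curvature excludes both.

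Several ingredients have a history. Finite rank commutators with half-space projections go back to Connes and Linnell \cite{Li}. Our dimension count is akin to Aomoto's index formula on trees \cite{Ao}, and the use of disjoint shadows to Powers' averaging \cite{Po}. The walls are those of Wise \cite{Wi}. Section \ref{sec:wave} relies on Kato's smoothness method \cite{Ka} and on a variant of the Birman--Kato invariance principle.

\subsection{Outlines}
Section \ref{sec:prelim} collects the background and describes the walls in cases (A)--(C). The flux is defined in Section \ref{sec:flux}. It is bounded from below in Section \ref{sec:lower}, which proves Theorem 1. Section \ref{sec:wave} studies $e^{itA}$ for large $t$, and Theorem 2 is proved in Section \ref{sec:end}.

\subsection{Notations and conventions}
We write $a\preceq b$ if $a\le Cb$ for some constant $C$. Inner products are linear in the first variable, and $|v\rangle\langle v|$ is the operator $w\mapsto\langle w,v\rangle v$. Functions on $G$ act on $\ell^2(G)$ by multiplication, and $(\tau_t\xi)(g)=\xi(gt)$. We put $\cR=\lambda(G)'$, $\cA=\{A\}''$ and $\|b\|_2=\|b\delta_e\|$ for $b\in\cR$. A unitary representation is \emph{tempered} if it is weakly contained in $\lambda$.

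\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic groups}\label{sub:hyp}
Fix a word metric on a hyperbolic group $G$. Let $(g|h)_z$ be the Gromov product, with $z=e$ if omitted, and let $\delta$ be a hyperbolicity constant. For a fixed small $\e>0$, the chain construction of \cite[Chapter 7]{GH} gives metrics $d_z$ on $G$ with
$$e^{-\e(g|h)_z}\preceq d_z(g,h)\le e^{-\e(g|h)_z}\qquad(g\ne h),$$
uniformly in $z$, and a visual metric on $\partial G$.

We use property RD, due to Jolissaint and de la Harpe, in the following form (see \cite[Section 2]{BG}). For every tempered $\pi$,
\begin{equation}\label{eq:RD}
\sum_{|g|\le\ell}|\langle\pi(g)v,w\rangle|^2\preceq(1+\ell)^3\|v\|^2\|w\|^2.
\end{equation}

\subsection{The spherical series}
For direct integrals we refer to \cite[Chapter 8]{Di}. As $\delta_e$ is cyclic for $\lambda$, every spectral measure of $A$ is absolutely continuous with respect to $\mu$. For almost every $x$, the representation $(\pi_x,\cH_x)$ is tempered, $v_x$ is a cyclic unit vector, and
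\begin{equation}\label{eq:eigen}
\sum_{s\in S}\overline{a_s}\,\pi_x(s)v_x=xv_x.
\end{equation}
For $\xi=\int^\oplus\xi_x\,d\mu$ we have $\xi(g)=\int\langle\xi_x,\pi_x(g)v_x\rangle\,d\mu(x)$.

\subsection{Walls and gates}
\begin{defn}
A \emph{wall system} is a $G$-set $\cW$ with an equivariant family of non-constant functions $\chi_W:G\to\{0,1\}$, $W\in\cW$. The \emph{carrier} $L_W$ is the set of endpoints of the edges along which $\chi_W$ jumps. We require $\cW_e=\{W: e\in L_W\}$ to be finite.

A system of \emph{gates} is a family of sets $F_{W,g}\subset G$, $g\in L_W$, which are pairwise disjoint for fixed $W$ and satisfy $hF_{W,g}=F_{hW,hg}$.
\end{defn}
One should think of $F_{W,g}$ as the set of points from which the carrier is entered at $g$. The operator $J_W=[\chi_W,A]$ is skew-adjoint, and its support projection $\Pi_W$ satisfies $\Pi_W\le1_{L_W}$. Put
$$m=|\cW_e|,\qquad r=\sum_{W\in\cW_e}\langle\Pi_W\delta_e,\delta_e\rangle,\qquad
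\Delta=\max_{o\in G}\#\{W\in\cW_e: o\notin F_{W,e}\}.$$
By the definition of $\Delta$,
\begin{equation}\label{eq:gates}
\sum_{W\in\cW_e}1_{F_{W,e}}\ge m-\Delta.
\end{equation}

If a group $C$ acts freely on a set $Z$, its commutant on $\ell^2(Z)$ carries the trace $\Tr T=\sum_{z\in C\backslash Z}\langle T\delta_z,\delta_z\rangle$. The dimension of an invariant subspace is the trace of its projection.

Let $W_i$ be representatives of the finitely many $G$-orbits in $\cW$, with stabilizers $C_i$ and carriers $L_i$. Let $D_i$ be a set of representatives of $C_i\backslash L_i$. The action of $G$ on pairs $(W,g)$ with $g\in L_W$ is free. Hence, for every $G$-invariant function $\Psi$ of such pairs,
\begin{equation}\label{eq:transport}
\sum_i\sum_{g\in D_i}\Psi(W_i,g)=\sum_{W\in\cW_e}\Psi(W,e).
\end{equation}
In particular $\sum_i\Tr1_{L_i}=m$ and $\sum_i\Tr\Pi_{W_i}=r$. We put $F_i=\bigcup_{g\in D_i}F_{W_i,g}$. Its translates under $C_i$ are pairwise disjoint.

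\begin{lem}\label{lem:iso}
In a von Neumann algebra with a finite trace, let $J$ be skew-adjoint and let $q$ be a projection with $\|qJq\|<\theta$. Then
$$\Tr q\le\Tr1-\tfrac12\Tr1_{[\theta,\infty)}(|J|).$$
\end{lem}
\begin{proof}
Let $\Pi^\pm=1_{[\theta,\infty)}(\pm iJ)$. Then $q\wedge\Pi^\pm=0$, so $\Tr q\le\Tr1-\Tr\Pi^\pm$. Take the average of the two inequalities.
\end{proof}

\subsection{Examples of wall systems}
\begin{prop}\label{prop:examples}
In cases \textup{(A)--(C)} there is a wall system with gates such that $r>2\Delta$.
\end{prop}
In cases (A) and (B) we use two observations. A set of edges which meets the boundary of each $2$-cell an even number of times is the set of jumps of exactly two functions $\chi$ and $1-\chi$; we put both in $\cW$. If these edges are pairwise disjoint, then $J_W$ is a sum of invertible $2\times2$ blocks and $\Pi_W=1_{L_W}$.

\begin{proof}[Proof in case \textup{(A)}]
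Make each polygon a regular hyperbolic polygon, with the side length of the right-angled octagon. Its angles are at least $\pi/2$. Its circumradius is at least $r_8$, where $\cosh r_8=1+\sqrt2$. The complex is CAT($-1$) by the link condition \cite[II.5]{BH}.

Join the midpoints of opposite sides in each polygon, and glue these segments at their endpoints. Each resulting connected graph maps to the complex by a local isometry, so it embeds as a convex tree $\cT$. The edges crossed by $\cT$ define two functions $\chi_W$, and $\cT$ separates their level sets. These edges are perpendicular to $\cT$, so the endpoints of such an edge project onto its midpoint. Hence they are pairwise disjoint, and $r=m=2|S|$.

The centres of the polygons cut $\cT$ into open stars around the midpoints. Let $F_{W,g}$ consist of the $o$ with $\chi_W(o)=\chi_W(g)$ whose projection to $\cT$ lies in the same open star as that of $g$.

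Suppose that $\cT$ crosses the edge $[e,s]$ at $y$ and that $o\notin F_{W,e}$. We claim that the direction of $[e,o]$ lies in the open star of the vertex $s$ in the link of $e$. If $[e,o]$ meets $\cT$, perpendicularity gives $\angle_e(y,o)<\pi/2$, and the claim follows.

Otherwise, the segment from $y$ to the projection of $o$ contains the centre $c$ of a polygon with side $[e,s]$. By convexity of the distance to $o$, we have $\angle_c(y,o)\ge\pi/2$. So $\beta=\angle_c(e,o)\ge3\pi/8$. Put $\alpha=\angle_e(c,o)$. Comparison with $\mathbb H^2$ gives
$$\tan(\alpha/2)\tan(\beta/2)\le e^{-r_8}<0.22.$$
As $\tan(3\pi/16)>0.66$, we get $\tan(\alpha/2)<1/3$, hence $\alpha<\pi/4$. Thus $[e,o]$ starts in the interior of this polygon, which proves the claim.

A point of a graph lies in at most two open stars. Therefore $\Delta\le4$, while $r\ge10$.
\end{proof}

\begin{proof}[Proof in case \textup{(B)}]
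Call \emph{cells} the embedded cycles of the Cayley graph labelled by relators. A path common to two distinct cells is shorter than $1/12$ of each. By Greendlinger's lemma \cite[V.4]{LS}, a non-trivial reduced path with equal endpoints contains a subpath of some cell $R$ of length $>\frac34|R|$.

Cut each edge in two, and consider the equivalence relation on half-edges generated by being antipodal in a cell. Let $\fe$ be an edge. A geodesic starting at an endpoint of $\fe$ is \emph{clean for $\fe$} if it does not begin with $\fe$ and, for each cell $R\supset\fe$, its maximal initial segment in $R$ has length $<|R|/12$.

A geodesic from $g$ is clean for all but at most two edges at $g$. Indeed, at most one cell $R$ contains an initial segment of length $\ge|R|/12$, and one of the two edges of this cell at $g$ is the first edge of the geodesic.

\emph{Claim.} Let $h,h'$ be equivalent half-edges, contained in edges $\fe,\fe'$. Let $g,g'$ be endpoints of $\fe,\fe'$, with $(h,g)\ne(h',g')$. Then there are no geodesics $\alpha,\alpha'$ from $g,g'$ to a common vertex which are clean for $\fe,\fe'$ respectively.

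Suppose they exist. If $h=h'$, the path $\alpha^{-1}\fe\alpha'$ is reduced. A subpath of it lying in a cell $R$ is either geodesic, or contains $\fe$ and has length $<1+|R|/6$. This contradicts Greendlinger's lemma.

If $h\ne h'$, take a shortest chain $h=h_0,\dots,h_n=h'$ with $h_{i-1},h_i$ antipodal in a cell $R_i$. Then $R_i\ne R_{i+1}$. Let $\fe_i$ be the edge containing $h_i$. Starting from $g$, follow successively the arcs $\sigma_i$ of $R_i$ which join $\fe_{i-1}$ to $\fe_i$ and contain neither edge. Add $\fe_n$ to $\sigma_n$ if this is needed to end at $g'$. Then
$$\tfrac12(|R_i|-3)\le|\sigma_i|\le\tfrac12(|R_i|+1).$$
Reduce the path $\alpha^{-1}\sigma_1\cdots\sigma_n\alpha'$. Fewer than $|R_i|/12$ edges cancel at each end of $\sigma_i$, so a segment $\sigma_i'$ longer than $|R_i|/12$ survives. Let $\gamma$ be a subpath of the reduced path which lies in a cell $R$.

Suppose first that $R=R_i$ and that $\gamma$ contains an edge of $\sigma_i'$, for some $i$. By small cancellation and cleanliness, $\gamma$ extends past each end of $\sigma'_i$ by less than $|R|/12$. So $|\gamma|<\frac23|R|+\frac12\le\frac34|R|$.

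Otherwise $\gamma$ contains no entire $\sigma_i'$. It then lies in two consecutive segments of the path, at most one of which comes from $\alpha$ or $\alpha'$. So $|\gamma|\le|R|/2+|R|/12$. Again Greendlinger's lemma is contradicted, and the claim is proved.

Applied to trivial geodesics, the claim shows that the half-edges of a class lie in pairwise disjoint edges. These edges define two functions $\chi_W$, and $r=m=4|S|$. Choose geodesics from $g$ to $o$ equivariantly. Let $F_{W,g}$ be the set of $o$ for which the chosen geodesic is clean for the edge of $W$ at $g$. By the claim these are gates. Finally $\Delta\le8$, while $r\ge24$.
\end{proof}

\begin{proof}[Proof in case \textup{(C)}]
Put $K_i=\langle s_{i-1},s_{i+1}\rangle$ and $G_i=K_i\times\langle s_i\rangle$. Fix a coset $gG_i$. By the normal form in graph products, each $o\in G$ is uniquely $pw$, where $p\in gG_i$ and no reduced expression of $w$ begins with a syllable in $G_i$. Call $p$ the projection of $o$.

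For $W=gK_i$, let $\chi_W(o)=1$ when this projection lies in $gK_i$. The carrier is $gG_i$, and we take the fibres of the projection as gates. The jumps of $\chi_W$ form disjoint stars with $k-1$ leaves. So the diagonal entries of $\Pi_W$ are $1$ at the centres and $1/(k-1)$ at the leaves, which gives $r=2n$.

The possible first syllables of $o$ have at most two indices, and these are consecutive. Hence the projection of $o$ to $G_i$ differs from $e$ for at most four values of $i$. Thus $\Delta\le4k$.
\end{proof}

\section{The flux through a cut}\label{sec:flux}
\begin{defn}
A \emph{cut} is a function $f:G\to[0,1]$, together with a bounded weight $\omega\ge0$ on $G$, such that $|f(g)-f(gs)|\preceq\omega(g)\omega(gs)$ for $g\in G$, $s\in S$.
\end{defn}
The commutator $J=[f,A]$ has entries $J(g,h)=(f(g)-f(h))A(g,h)$. It factors as $J=\omega J'\omega$ with $J'$ bounded.

Let $(\pi,\cH)$ be a unitary representation. A vector $w$ is \emph{$f$-bounded}, with constant $M$, if
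$$\sum_g\omega(g)^2|\langle w,\pi(g)y\rangle|^2\le M\|y\|^2\qquad\text{for all }y\in\cH.$$
The \emph{flux} of a finite rank operator $D$ on $\cH$ is the form
$$\Phi_f(D)(w,w')=\sum_{g,h\in G}J(g,h)\,\langle\pi(g)D\pi(h)^{-1}w,w'\rangle.$$
The sum converges absolutely when $w$ and $w'$ are $f$-bounded.

We use two kinds of cuts. The first is $f=\chi_W$, with $\omega=1_{L_W}$. The second, for hyperbolic $G$, is a \emph{Lipschitz cut}: $|f(g)-f(gs)|\preceq e^{-\e|g|}$, with $\omega(g)=e^{-\e|g|/2}$. For a Lipschitz cut, \eqref{eq:RD} shows that every vector $w$ of a tempered representation is $f$-bounded, with constant $\preceq\|w\|^2$.

\begin{defn}
A finite family of cuts is \emph{detecting} if, for every tempered representation and every non-zero self-adjoint $D$ of rank at most two, some $f$ in the family has $\Phi_f(D)\ne0$.
\end{defn}

For $z=x+i\eta$ with $\eta>0$, put
$$R_z=(A-z)^{-1},\qquad \xi_z=\sqrt\eta\,R_z\delta_e,\qquad I(z)=\|\xi_z\|^2=\int\frac{\eta\,d\mu(y)}{(y-x)^2+\eta^2}.$$
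Since $I/\pi$ is the Poisson integral of $\mu$, Theorem 1 amounts to the boundedness of $I$.

\begin{lem}\label{lem:upper}
In the representation $\lambda$, the flux $\Phi_f(|\xi_z\rangle\langle\xi_z|)$ is given by the operator $\eta R_zJR_z^*$. This operator has norm at most $1$.
\end{lem}
\begin{proof}
The first assertion holds because $\lambda(g)\xi_z=\sqrt\eta R_z\delta_g$. Next, $R_zJR_z=[R_z,f-\frac12]$ has norm at most $1/\eta$, and $R_z^*=R_zU$ for a unitary $U$.
\end{proof}

\section{Lower bounds for the flux and absolute continuity}\label{sec:lower}
In each of our cases we show that $I$ is bounded and that a detecting family exists. Theorem 1 follows from Propositions \ref{prop:examples}, \ref{prop:ac} and \ref{prop:long}.

\subsection{Groups with walls}
In this subsection we assume given a wall system with gates such that $r>2\Delta$.

\begin{prop}\label{prop:ac}
The function $I$ is bounded.
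\end{prop}
\begin{proof}
Choose $\theta>0$ so small that
$$r_\theta=\sum_{W\in\cW_e}\langle1_{[\theta,\infty)}(|J_W|)\delta_e,\delta_e\rangle>2\Delta.$$
Let $V_W:\ell^2(L_W)\to\ell^2(G)$ be the restriction of $\sqrt\eta R_z$. Let $q_W$ and $P_W$ be the spectral projections of $V_W^*V_W$ and $V_WV_W^*$ for $[2/\theta,\infty)$. They depend equivariantly on $W$ and have the same trace.

By Lemma \ref{lem:upper}, $\|V_WJ_WV_W^*\|\le1$. Polar decomposition then gives $\|q_WJ_Wq_W\|\le\theta/2$. Lemma \ref{lem:iso} and \eqref{eq:transport} yield
$$\sum_i\Tr P_{W_i}\le m-r_\theta/2.$$

On the other hand, $F_i$ is contained in a fundamental domain of $C_i$. So, with $v=\xi_z/\|\xi_z\|$, formula \eqref{eq:transport} gives
$$\sum_i\Tr P_{W_i}\ge\sum_i\|1_{F_i}P_{W_i}\|_{HS}^2=\sum_{W\in\cW_e}\|1_{F_{W,e}}P_W\|_{HS}^2\ge\sum_{W\in\cW_e}\|1_{F_{W,e}}P_Wv\|^2.$$
For $W\in\cW_e$ we have $\xi_z=V_W\delta_e$, so $\|v-P_Wv\|^2\le2/(\theta I(z))$. By \eqref{eq:gates}, the last sum is at least $m-\Delta-2m\sqrt{2/(\theta I(z))}$. Comparing the two bounds,
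$$I(z)\le\frac{32\,m^2}{\theta\,(r_\theta-2\Delta)^2}.\qedhere$$
\end{proof}

\begin{prop}\label{prop:detect}
The family $(\chi_{W_i})_i$ is detecting.
\end{prop}
\begin{proof}
Let $(\pi,\cH)$ be tempered. Let $D=\sum_{j=1}^k\kappa_j|v_j\rangle\langle v_j|$, with $k\ge1$, orthonormal $v_j$ and non-zero real $\kappa_j$. Suppose that all the fluxes of $D$ vanish.

Let $\cI_i\subset\ell^2(L_i)\otimes\BC^k$ be the closure of the space of functions
$$(g,j)\mapsto\langle w,\pi(g)v_j\rangle,$$
where $w$ runs over the $\chi_{W_i}$-bounded vectors. This space is $C_i$-invariant. By assumption, the compression of $J_{W_i}\otimes\operatorname{diag}(\kappa_j)$ to $\cI_i$ is zero. Letting $\theta\to0$ in Lemma \ref{lem:iso}, we get
\begin{equation}\label{eq:dimup}
\sum_i\dim\cI_i\le k(m-r/2).
\end{equation}

Since $\pi$ is tempered, it is a representation of $C_r^*(G)$. It therefore extends to a unital representation of $B(\ell^2(G))$ on a larger space $\cK\supset\cH$. We keep the notation $\pi$ for $G$, and write $E(F)$ for the image of $1_F$. Let $P_W$ be the projection onto the closed span of the vectors $\pi(g)v_j$ with $g\in L_W$. By \eqref{eq:transport} and \eqref{eq:gates},
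\begin{equation}\label{eq:dimlow}
\sum_i\|P_{W_i}E(F_i)\|_{HS}^2\ge\sum_{W\in\cW_e}\sum_j\|E(F_{W,e})v_j\|^2\ge k(m-\Delta).
\end{equation}

Fix $i$ and orthonormal vectors $y_1,\dots,y_n\in E(F_i)\cK$. Their $C_i$-translates are orthonormal, so they define an equivariant isometry $Y:\ell^2(C_i)^n\to\cK$. For finitely supported $\alpha$, the projection of $Y\alpha$ to $\cH$ is $\chi_{W_i}$-bounded, by Bessel's inequality. Thus
$$(N\alpha)(g,j)=\langle Y\alpha,\pi(g)v_j\rangle$$
defines an equivariant operator with values in $\cI_i$. Its adjoint sends the basis vector indexed by $(g,j)$ to $Y^*\pi(g)v_j$. In particular $N$ is closable, and polar decomposition gives
$$\sum_l\|P_{W_i}y_l\|^2=\Tr(Y^*P_{W_i}Y)\le\dim\overline{\operatorname{ran}N^*}=\dim\overline{\operatorname{ran}N}\le\dim\cI_i.$$
Hence $\|P_{W_i}E(F_i)\|^2_{HS}\le\dim\cI_i$. Now \eqref{eq:dimup} and \eqref{eq:dimlow} contradict $r>2\Delta$.
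\end{proof}

\subsection{General hyperbolic groups}\label{sub:long}
Let $G$ and $S_0$ be as in case (D). Distances are measured in the word metric of $S_0$. By \cite[Theorem 2.24]{DGO}, $G$ contains a hyperbolically embedded free subgroup $\Lambda=\langle b_0,b_1,c\rangle$ of rank three. Such a subgroup is undistorted and almost malnormal \cite[Section 4]{DGO}. This has two standard consequences. Geodesics in the trees $g\Lambda$ are uniform quasi-geodesics of $G$. For each $M$, the intersection of $\Lambda$ with the $M$-neighbourhood of another coset $g\Lambda$ has uniformly bounded diameter.

We shall fix a large even integer $N$, and then a large integer $n$. Put $k=n^7$. Choose $kN$ distinct positive words $w_{ij}$ of length $n$ in $b_0,b_1$, and set
$$s_i=(cw_{i1})(cw_{i2})\cdots(cw_{iN}),\qquad S_1=\{s_1^{\pm1},\dots,s_k^{\pm1}\},\qquad S=S_0\cup S_1.$$
A subword of $s_i$ of length $2(n+1)$ contains a whole block $cw_{ij}$, and this block determines $i$ and its own position. Therefore:
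\begin{itemize}
\item[$(*)$] two distinct paths in the tree $\Lambda$ labelled by words among $s_1,\dots,s_k$ share fewer than $2(n+1)$ edges.
\end{itemize}
In particular the $s_i$ are free generators of a subgroup. Kesten's formula \cite{Ke} gives $\|A\|\le|S_0|+2\sqrt{2k}$.

Below, $C_1,C_2,\dots$ are independent of $n$ and $N$. By $(*)$, distinct $s,s'\in S_1$ satisfy $(s|s')\le C_1n$. So the shadows
$$\Sh(s)=\{g\in G:(g|s)>C_1n+\delta\},\qquad s\in S_1,$$
are pairwise disjoint. For $N$ large we have $s\in\Sh(s)$. Let $y_s$ be the midpoint of the tree path from $e$ to $s$, so that $y_{s^{-1}}=s^{-1}y_s$.

\begin{lem}\label{lem:shadow}
Let $N$ and $n$ be large, and let $s\in S_1$. If $\{g,h\}\ne\{e,s\}$ is an edge of the Cayley graph of $(G,S)$ with $(g|h)_{y_s}\le n$, then $g\in\Sh(s)$ and $s^{-1}h\in\Sh(s^{-1})$.
\end{lem}
\begin{proof}
The second assertion is the first one for $s^{-1}$, after translation. Write $y=y_s$ and suppose $g\notin\Sh(s)$. Since $(y|s)\ge Nn/C_2$, hyperbolicity gives $(g|y)\le C_1n+2\delta$ when $N$ is large.

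Let $p\in[e,y]$ be at distance at least $C_3n$ from both ends. The triangle $e,y,g$ is thin, so $p$ is at bounded distance from $[y,g]$. As $(g|h)_y\le n$, it is also at bounded distance from $[g,h]$. Thus $[g,h]$ stays at bounded distance from a segment of $[e,y]$ of length at least $Nn/C_2-2C_3n$.

For $N$ large this forces $g^{-1}h\in S_1$, and then $g\Lambda=\Lambda$. It follows that the tree paths from $g$ to $h$ and from $e$ to $s$ share at least $Nn/C_4-C_4n$ edges. For $N$ large, $(*)$ shows that they coincide, which is a contradiction.
\end{proof}

We now fix $N$. For $s\in S_1$, the function $f_s(g)=d_{y_s}(g,e)$ is a Lipschitz cut. It satisfies
$$|f_s(g)-f_s(h)|\le e^{-\e(g|h)_{y_s}},\qquad f_s(s)-f_s(e)\ge c_0,$$
with $c_0>0$ independent of $n$ and $s$.

\begin{prop}\label{prop:long}
For $n$ large, the family $(f_s)_{s\in S_1}$ is detecting and $I\le2/c_0$.
\end{prop}
\begin{proof}
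Let $\pi$ be tempered, and let $D$ be self-adjoint, of rank at most two and of norm $1$. Choose a unit vector $v$ with $Dv=\pm v$. We show that for some $s\in S_1$,
\begin{equation}\label{eq:goal}
|\Phi_{f_s}(D)(\pi(s)v,v)|\ge c_0/2.
\end{equation}
Together with Lemma \ref{lem:upper}, this proves both assertions. The implied constants below do not depend on $n$, $\pi$ or $D$.

Let $P$ be the range projection of $D$, and put $\psi(g)=\|P\pi(g)^{-1}v\|$. By \eqref{eq:RD}, $\sum_{|g|\le\ell}\psi(g)^2\preceq(1+\ell)^3$. In the sum defining the flux, the term $(g,h)=(e,s)$ has modulus at least $c_0$. Every other term has modulus at most
$$e^{-\e(g|h)_{y_s}}A(g,h)\,\psi(g)\,\psi(s^{-1}h).$$
There is $\ell\preceq n$ such that $(g|h)_{y_s}\ge\max\{|g|,|s^{-1}h|\}-\ell$ on all edges.

Consider first the terms with $(g|h)_{y_s}>n$. Put $\vartheta(g)=e^{-\e\max\{|g|-\ell,0\}/4}$. These terms contribute at most
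$$e^{-\e n/2}\,\|A\|\,\|\vartheta\psi\|^2\preceq e^{-\e n/2}\sqrt k\,n^3.$$

For the remaining terms, let $\beta_s$ be the $\ell^2$-norm of $\psi$ on $\Sh(s)\cap\{|g|\le\ell+n\}$. By Lemma \ref{lem:shadow}, whose conclusion also holds for $(g,h)=(s,e)$, they contribute at most $\|A\|\beta_s\beta_{s^{-1}}$. The shadows are disjoint, so
$$\frac1{2k}\sum_{s\in S_1}\|A\|\beta_s\beta_{s^{-1}}\le\frac{\|A\|}{2k}\sum_{s\in S_1}\beta_s^2\preceq\frac{n^3}{\sqrt k}=n^{-1/2}.$$
Both errors tend to $0$ as $n\to\infty$, which gives \eqref{eq:goal}.
\end{proof}

\subsection{Coxeter groups}
When the walls are mirrors, gates are not needed for absolute continuity. The following complement is not used later.

\begin{prop}\label{prop:cox}
Let $(G,S)$ be a Coxeter system, with $a_s=1$. Let $d$ be the largest size of a subset of $S$ generating a finite group. If $|S|>2d$, then $I\le|S|/(|S|-2d)$.
\end{prop}
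\begin{proof}
Let $\cW$ be the set of half-spaces, so that $m=2|S|$. Let $t_W$ be the reflection in the wall of $W$, and put $\sigma_W=2\chi_W-1$. Each edge crossing this wall joins a vertex $g$ to $t_Wg$. Hence $\lambda(t_W)J_W=-\sigma_W1_{L_W}$.

As $\lambda(t_W)$ commutes with $R_z$, Lemma \ref{lem:upper} shows that $T_W=\eta R_z\sigma_W1_{L_W}R_z^*$ is a contraction. Its range has dimension at most $\Tr1_{L_W}$. By \eqref{eq:transport},
$$2|S|\ge\sum_i\Tr(\sigma_{W_i}T_{W_i})=\sum_{o\in G}|\xi_z(o)|^2\sum_{W\in\cW_e}\sigma_W(e)\sigma_W(o).$$
The wall of $s$ separates $e$ from $o$ exactly when $|so|<|o|$, and these $s$ generate a finite group. So the inner sum is at least $2(|S|-2d)$.
\end{proof}
For $p$ even, the graph of the tessellation $\{p,q\}$ is the Cayley graph of the reflection group of a $q$-gon with angles $2\pi/p$. For $q\ge5$ the proposition applies with $d=2$.

\section{Asymptotics of the wave group}\label{sec:wave}
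From now on $d\mu=\rho\,dx$ with $\rho$ bounded. We put $\Sigma=\{\rho>0\}$, which we may take to be bounded.

Fix a cut $(f,\omega)$. A vector $\xi\in\ell^2(G)$ is \emph{admissible} if almost all $\xi_x$ are $f$-bounded with a common constant. In this case
$$\widehat\xi(x)(g)=\rho(x)\,\omega(g)\,\langle\xi_x,\pi_x(g)v_x\rangle$$
defines an element of $L^2(\Sigma,dx;\ell^2(G))$. For bounded Borel $h$,
\begin{equation}\label{eq:hat}
\omega\,h(A)\xi=\int h(x)\,\widehat\xi(x)\,dx.
\end{equation}
Write $\Phi_x$ for the flux $\Phi_f(|v_x\rangle\langle v_x|)$ in $\pi_x$. Then
\begin{equation}\label{eq:shell}
\langle J'\widehat\xi(x),\widehat\zeta(x)\rangle=\rho(x)^2\,\Phi_x(\xi_x,\zeta_x).
\end{equation}
Let $\sK$ be the Hilbert transform on $L^2(\Sigma)$, with kernel $\mathrm{p.v.}\,1/(y-x)$. It is bounded and skew-adjoint, and it acts on vector-valued functions coordinatewise.

\begin{lem}\label{lem:hilbert}
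If $\xi,\zeta$ are admissible and $|h|=1$, then
$$\langle fh(A)\xi,h(A)\zeta\rangle-\langle f\xi,\zeta\rangle=\big\langle(\bar h\sK h-\sK)J'\widehat\xi,\widehat\zeta\big\rangle.$$
\end{lem}
\begin{proof}
We have $[f,A^n]=\sum_{j<n}A^j\omega J'\omega A^{n-1-j}$. So, for polynomials $h$, \eqref{eq:hat} gives
$$\langle[f,h(A)]\xi,\zeta\rangle=\iint\frac{h(y)-h(x)}{y-x}\langle J'\widehat\xi(y),\widehat\zeta(x)\rangle\,dy\,dx=\langle[\sK,h]J'\widehat\xi,\widehat\zeta\rangle.$$
The two outer terms are continuous under bounded pointwise limits, so they agree for every bounded Borel $h$. Now replace $\zeta$ by $h(A)\zeta$.
\end{proof}

\begin{lem}\label{lem:commute}
Let $|h_t|=1$ and $h_t\to0$ weak$^*$ in $L^\infty(\Sigma)$. Let $\xi,\zeta$ be admissible, and put $\xi^t=h_t(A)\xi$ and $\zeta^t=h_t(A)\zeta$. Then, for every unitary $u\in\cR$,
$$\langle fu\xi^t,u\zeta^t\rangle-\langle f\xi^t,\zeta^t\rangle\longrightarrow0.$$
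\end{lem}
\begin{proof}
The difference equals $\langle[f,u]\xi^t,u\zeta^t\rangle$. For each $g\in G$, replacing $v_x$ by $\pi_x(g)v_x$ in \eqref{eq:hat} writes $\omega\tau_g\xi^t$ as the integral of $h_t$ against a fixed element of $L^2(\Sigma;\ell^2(G))$. So $\|\omega\tau_g\xi^t\|\to0$. Since $S$ generates $G$, it follows that $\|[f,b]\xi^t\|\to0$ for every finite linear combination $b$ of right translations.

By Kaplansky's density theorem we can choose such a $b$ with $\|b\|\le1$ and $\|u-b\|_2$ as small as we like. We have
$$|\langle[f,u-b]\xi^t,u\zeta^t\rangle|\le\|(u-b)\xi^t\|+\|(u-b)^*u\zeta^t\|.$$
Let $U\in\cR$ be unitary and let $\xi'$ be finitely supported. The operator $(u-b)U$ commutes with $\lambda$, and $\delta_e$ is a trace vector. Hence
$$\|(u-b)U\xi\|\le2\|\xi-\xi'\|+\|\xi'\|_{\ell^1}\|u-b\|_2.$$
The same holds for $(u-b)^*$ and $\zeta$. Both terms above can thus be made small uniformly in $t$.
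\end{proof}

Let $u\in\cR$ be a unitary with $u^*\cA u=\cA$. Then $u^*Au=T(A)$ for an automorphism $T$ of $\Sigma$ preserving the class of $\mu$. Moreover $(u\xi)_{Tx}=d(x)u_x\xi_x$, where $u_x$ is a unitary intertwiner from $\pi_x$ to $\pi_{Tx}$, and $d>0$ satisfies $d^2\,(T^{-1})_*\mu=\mu$. Put
$$v'_x=u_x^{-1}v_{Tx}\in\cH_x.$$

\begin{prop}\label{prop:invariance}
There is a real function $\kappa$, depending only on $u$, such that for every cut $f$ and almost every $x$,
$$\Phi_f\big(|v'_x\rangle\langle v'_x|-\kappa(x)|v_x\rangle\langle v_x|\big)=0.$$
\end{prop}
\begin{proof}
Put $Q_t(\xi,\zeta)=\langle fe^{itA}\xi,e^{itA}\zeta\rangle$. The operators $e^{-itx}\sK e^{itx}$ converge strongly to $\pm i\pi$ as $t\to\pm\infty$. So, for admissible $\xi,\zeta$, Lemma \ref{lem:hilbert} and \eqref{eq:shell} give
\begin{equation}\label{eq:limit}
\lim_{t\to+\infty}(Q_t-Q_{-t})(\xi,\zeta)=2\pi i\int\rho(x)\Phi_x(\xi_x,\zeta_x)\,d\mu(x).
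\end{equation}

Let $h_t=e^{itT}$. As $T$ preserves the measure class, the Riemann--Lebesgue lemma shows that $h_t\to0$ weak$^*$ when $|t|\to\infty$. Choose $t_n\to+\infty$ such that $\bar h_{t_n}\sK h_{t_n}-h_{t_n}\sK\bar h_{t_n}$ converges in the weak operator topology. The commutator $[\sK,x]$ has rank one, so $\bar h_t[\sK,x]h_t\to0$ weakly. Hence the limit commutes with multiplication by $x$. Being skew-adjoint, it is multiplication by $2\pi i\kappa_0$ for a real function $\kappa_0$.

Let $\xi,\zeta$ be admissible and supported on a set where $d$ is bounded. Then $u\xi$ and $u\zeta$ are admissible. We have $e^{itA}u=uh_t(A)$. By Lemmas \ref{lem:commute} and \ref{lem:hilbert},
$$\lim_n(Q_{t_n}-Q_{-t_n})(u\xi,u\zeta)=2\pi i\int\kappa_0(x)\rho(x)\Phi_x(\xi_x,\zeta_x)\,d\mu(x).$$
By \eqref{eq:limit} and a change of variables, the same limit equals
$$2\pi i\int\rho(Tx)\,\Phi_f(|v_x'\rangle\langle v_x'|)(\xi_x,\zeta_x)\,d\mu(x).$$
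We may replace $\xi$ by $1_B(A)\xi$ for any Borel set $B$, so the two integrands agree almost everywhere.

Put $\kappa(x)=\kappa_0(x)\rho(x)/\rho(Tx)$. Suppose that the conclusion failed on a set of positive measure. The measurable selection theorem would then provide sections $\xi_x,\zeta_x$ of norm at most $1$, $f$-bounded with constant $1$, on which the integrands differ. Restricting them to a set of positive measure where $d$ is bounded gives a contradiction.
\end{proof}

\begin{prop}\label{prop:boundary}
Let $G$ be infinite and hyperbolic. There is a unital representation $E$ of $C(\partial G)$ on $\ell^2(G)$ which commutes with $A$ and satisfies $\lambda(g)E(\varphi)\lambda(g)^{-1}=E(\varphi\circ g^{-1})$.
\end{prop}
\begin{proof}
Choose points $\hat g\in\partial G$ with $|g|-(g|\hat g)$ bounded. For $\varphi\in C(\partial G)$ put $f_\varphi(g)=\varphi(\hat g)$. If $\varphi$ is Lipschitz with values in $[0,1]$, then $f_\varphi$ is a Lipschitz cut. By \eqref{eq:RD}, formula \eqref{eq:hat} then holds for every $\xi\in\ell^2(G)$, and
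$$\int_\BR\|\omega e^{-itA}\xi\|^2dt=2\pi\|\widehat\xi\,\|^2\preceq\|\rho\|_\infty\|\xi\|^2.$$
Put $E_t(\varphi)=e^{itA}f_\varphi e^{-itA}$. Its derivative is $-ie^{itA}\omega J'\omega e^{-itA}$. By the Cauchy--Schwarz inequality, for $t<t'$,
$$\|E_{t'}(\varphi)\xi-E_t(\varphi)\xi\|^2\preceq\int_t^{t'}\|\omega e^{-isA}\xi\|^2ds.$$
So $E_t(\varphi)$ has a strong limit $E(\varphi)$ as $t\to+\infty$. By linearity and density this holds for every continuous $\varphi$.

The limit is a unital $*$-homomorphism and commutes with each $e^{isA}$. Finally, $\lambda(g)f_\varphi\lambda(g)^{-1}-f_{\varphi\circ g^{-1}}$ is a function vanishing at infinity, hence a compact operator. Since $e^{-itA}\to0$ weakly, covariance follows.
\end{proof}

\section{Properties of the spherical series}\label{sec:end}
We place ourselves in one of the cases (A)--(D). By Section \ref{sec:lower}, $\rho$ is bounded and there is a detecting family of cuts.

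\begin{prop}\label{prop:masa}
Every unitary of $\cR$ which normalizes $\cA$ belongs to $\cA$. Thus $\cA$ is a singular maximal abelian subalgebra of $\cR$.
\end{prop}
\begin{proof}
Let $u$ be such a unitary, and apply Proposition \ref{prop:invariance} to the detecting family. We obtain $|v'_x\rangle\langle v'_x|=\kappa(x)|v_x\rangle\langle v_x|$ almost everywhere, so $v'_x$ is a multiple of $v_x$.

By \eqref{eq:eigen}, these two vectors are eigenvectors of the same operator, with eigenvalues $Tx$ and $x$. Hence $Tx=x$. Now $u_x$ commutes with $\pi_x$ and preserves the line of a cyclic vector, so it is a scalar. Therefore $u\in\cA$.
\end{proof}

\begin{prop}\label{prop:irr}
On a Borel set of full measure, the representations $\pi_x$ are irreducible and pairwise inequivalent.
\end{prop}
\begin{proof}
By Mautner's theorem \cite[Section 8.5]{Di}, a decomposition along a maximal abelian subalgebra of the commutant has almost all its components irreducible. Restrict to a conull Borel set on which $\pi_x$ is irreducible and \eqref{eq:eigen} holds.

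On this set, the relation $\pi_x\simeq\pi_y$ is Borel \cite[Section 3.7]{Di}. Its classes are countable, since a self-adjoint operator on $\cH_x$ has only countably many eigenvalues. By the Feldman--Moore theorem \cite{FM}, it is the union of the graphs of countably many Borel involutions.

Let $T$ be one of them. The Lebesgue decomposition splits $\{x:Tx\ne x\}$ into two $T$-invariant Borel sets $B$ and $B'$, with $T_*\mu\sim\mu$ on $B$ and $T_*\mu\perp\mu$ on $B'$. Choose measurably unitary intertwiners from $\pi_x$ to $\pi_{Tx}$ for $x\in B$. Together with the identity outside $B$, they define a unitary of $\cR$ which normalizes $\cA$ and induces $T$ on $B$. Proposition \ref{prop:masa} forces $\mu(B)=0$.

Remove $B$, and remove from $B'$ a $\mu$-null set which carries $T_*\mu|_{B'}$. What remains contains no pair $x\ne Tx$. It suffices to do this for each of the involutions.
\end{proof}

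\begin{proof}[Proof of Theorem 2]
Assertion (1) is Proposition \ref{prop:irr}, and the last assertion is Proposition \ref{prop:masa}.

The representation $E$ of Proposition \ref{prop:boundary} commutes with $A$. It therefore disintegrates into unital representations $E_x$ of $C(\partial G)$, which are covariant with $\pi_x$ for almost every $x$. The spectral measure class $\nu_x$ of $E_x$ is quasi-invariant. As $\pi_x$ is irreducible, $\nu_x$ is ergodic and $E_x$ has constant multiplicity. So $\cH_x\simeq L^2(\partial G,\nu_x;\cK_x)$. By covariance, $\pi_x(g)$ differs from the quasi-regular action by a unitary which commutes with multiplications, that is, by a field of unitaries $c_x(g,\cdot)$. This proves (2).

Finally, $\phi=\lambda(\phi)\delta_e=\int^\oplus\pi_x(\phi)v_x\,d\mu(x)$, so (3) follows from Theorem 1.
\end{proof}

\end{document}
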